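\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{{\bf E}}
\newcommand{\Prob}{{\bf P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\N}{{\cal N}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\ii}{{\rm i}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\free}{{\rm free}}
\newcommand{\inn}{{\rm in}}
\newcommand{\out}{{\rm out}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}

\title{Estimates for all eigenvalues of random matrices with independent bounded elements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove non-asymptotic estimates for all the eigenvalues of an $N\times N$ Hermitian random matrix whose elements are independent and take values in sets of diameter one. Nothing else is assumed about their laws, means or variances.

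Our main result is that every eigenvalue is sub-Gaussian with an absolute constant, whatever its index and the dimension. This answers a question of Alon, Krivelevich and Vu (2002). The best earlier bound for the fluctuations of the $k$-th eigenvalue was of the order $\sqrt k$.

We use this result to show that every eigenvalue is close to the corresponding quantile of the free model of the matrix. For band matrices and inhomogeneous random graphs, the error is negligible as soon as the width or the degree is much larger than $\log N$. This condition is optimal. Earlier results on the whole spectrum in this generality required $(\log N)^4$.
\end{abstract}

\section{Introduction}

Let $H$ be an $N\times N$ Hermitian random matrix whose elements $\{H_{xy},\,x\le y\}$ are independent, and let
$$\lambda_1\ge\lambda_2\ge\dots\ge\lambda_N$$
be its eigenvalues. Estimates of the spectrum that hold for finite $N$ have been pursued in three directions.

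The first one concerns the spectral norm, which is reached through the high moments of $H$. Khorunzhiy \cite{K} estimated these moments for Gaussian band matrices of width $b$. He showed that the norm converges to the edge of the semicircle when $b\gg(\log N)^{3/2}$. The optimal condition $b\gg\log N$ is due to Sodin \cite{S} for unimodular elements and to Bandeira and van Handel \cite{BvH} for Gaussian ones. See \cite{LvHY,BBK} for sparse matrices.

The second direction concerns the position of the whole spectrum when the means and the variances are arbitrary. Here $H$ is compared with a deterministic operator that comes from free probability \cite{BBvH}.

The third direction concerns the fluctuations of one eigenvalue $\lambda_k$. For Gaussian elements they are controlled by the fact that $\lambda_k$ is a Lipschitz function of $H$. For general bounded elements the problem was posed by Alon, Krivelevich and Vu \cite{AKV}. A bound of the right order was known only for $k$ close to $1$ or to $N$.

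We study the last two problems under one assumption:
\begin{equation}
\hbox{each element $H_{xy}$ takes its values in a set of diameter at most $1$.}\tag{1.1}
\end{equation}
In section 2 we solve the third problem. In section 3 we use the solution to locate every eigenvalue. Section 4 contains the applications to band matrices and random graphs. Auxiliary relations are gathered in section 5.

The letters $C$ and $c$ denote positive absolute constants that may change from line to line. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable, $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm, and $\N_K(E)$ for the number of eigenvalues of a matrix $K$ that exceed $E$.

\subsection{Concentration of the eigenvalues}

Under (1.1), Talagrand's inequality \cite{T} shows that convex Lipschitz functions of $H$ are sub-Gaussian. This applies to $\lambda_1$ and $-\lambda_N$. The other eigenvalues are neither convex nor concave, and a general Lipschitz function on the discrete cube can fluctuate by a power of the number of variables.

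Alon, Krivelevich and Vu \cite{AKV} proved that $\lambda_k$ deviates from its median by more than $t$ with probability at most $4\exp(-ct^2/k^2)$. They suggested that the loss in $k$ comes only from the proof, and that every eigenvalue is as concentrated as $\lambda_1$. Meckes \cite{Me} improved the bound to
\begin{equation}
C\exp(-ct^2/k).\tag{1.2}
\end{equation}
To our knowledge, this is the best general estimate so far. For $k$ of the order $N$ it allows fluctuations of the order $\sqrt N$, which is the length of the whole spectrum of a Wigner matrix. Much finer results hold for mean-field ensembles \cite{EYY}, but they rely on the structure of the means and the variances.

We remove $k$ from (1.2). This is Theorem 2.1.

\subsection{The free model and the classical locations}

Put $A=\E H$ and choose Hermitian matrices $D_\alpha$ such that
\begin{equation}
S(Y):=\E\,(H-A)Y(H-A)=\sum_\alpha D_\alpha YD_\alpha .\tag{1.3}
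\end{equation}
Let $\{s_\alpha\}$ be free standard semicircular variables with trace $\tau$. The free model of $H$ is
$$H_\free=A\otimes1+\sum_\alpha D_\alpha\otimes s_\alpha .$$
We use two known facts \cite{Le,HT}. First,
$$\Big\|\sum_\alpha D_\alpha\otimes s_\alpha\Big\|\le2\sigma,\qquad \sigma^2=\|S(1)\|=\max_x\sum_y\Var H_{xy}.$$
Second, for non-real $z$ the matrix $M=({\rm id}\otimes\tau)(z-H_\free)^{-1}$ is the unique solution of
\begin{equation}
M^{-1}=z-A-S(M)\tag{1.4}
\end{equation}
such that $\im M/\im z<0$. In particular, the spectral distribution of $H_\free$ depends only on $A$ and $S$. We define the counting function and the classical locations by
\begin{equation}
\N_\free(E)=(\Tr\otimes\tau)\,{\bf 1}_{(E,\infty)}(H_\free),\qquad
\gamma_k=\inf\{E:\ \N_\free(E)\le k-\tfrac12\}.\tag{1.5}
\end{equation}
The points $\gamma_k$ belong to the spectrum of $H_\free$.

The Gaussian theory of \cite{BBvH,BCSvH} and the universality principle of \cite{BrvH} apply to dependent elements as well. Under (1.1), they bound the Hausdorff distance between the spectra of $H$ and $H_\free$ by
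\begin{equation}
C\big\{\sigma^{2/3}(\log N)^{2/3}+\sigma^{1/2}(\log N)^{3/4}+\log N\big\}\tag{1.6}
\end{equation}
with high probability. This is $o(\sigma)$ when $\sigma^2\gg(\log N)^4$. For the upper bound on the norm of a centered Gaussian matrix, the optimal power of the logarithm in such a condition was reached in \cite{BKNPW}.

In Theorem 3.1 we compare each $\lambda_k$ with $\gamma_k$. The error contains no power of $\sigma$, and it is $o(\sigma)$ when $\sigma^2\gg\log N$.

\subsection{Band matrices and random graphs}

For a band matrix with bounded elements, $\sigma^2$ is of the order of the width $b$. For a random graph it is at most the largest expected degree. So the condition $\sigma^2\gg\log N$ is the one known for the norm. It cannot be weakened, because outliers appear at this scale already in the homogeneous Erd\H os--R\'enyi graph \cite{ADK}. Our results extend the convergence of the norm to all the eigenvalues, including those at the edges of inner gaps and those created by the mean.

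\section{Fluctuations of the eigenvalues}

\subsection{Main result and the scheme of the proof}

\head{Theorem 2.1.} {\it There is an absolute constant $c>0$ such that, under (1.1),
\begin{equation}
\Prob\{|\lambda_k-\E\lambda_k|\ge t\}\le2e^{-ct^2}\tag{2.1}
\end{equation}
for all $N$, all $1\le k\le N$ and all $t\ge0$. In particular, $\Var\lambda_k\le C$.}

\medskip
\noindent{\it Remark.} The order of the bound is attained by a diagonal matrix with one random element. Applying the theorem to the Hermitian dilation, we get (2.1) for every singular value of a rectangular matrix whose independent elements satisfy (1.1). This includes the smallest one.

\medskip
We work with smoothed counting functions. Let $\varphi$ be equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $\varphi'(t)=140\,t^3(1-t)^3$ on $[0,1]$. To an interval $J=[E,E+w]$ we attach the functions
$$f(\lambda)=\varphi(t),\qquad h(\lambda)=t^2(1-t)^2\,{\bf 1}_{[0,1]}(t),\qquad t=(\lambda-E)/w .$$
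They satisfy
\begin{equation}
\min\{f,1-f\}+w|f'|+w^2|f''|\le Ch,\qquad h^2\le Cf(1-f).\tag{2.2}
\end{equation}
We put $F_J=F(H)=\Tr f(H)$ and denote by $n_J$ the number of eigenvalues of $H$ in the larger interval $[E-w,E+2w]$. We always assume that $w\ge w_0$, where $w_0\ge4$ is an absolute constant fixed in Lemma 2.1. Theorem 2.1 follows from two estimates.

\head{Proposition 2.1.} {\it Under (1.1),
\begin{equation}
\Var F_J\le \frac{C}{w^2}\,\E\Tr\big[f(H)(1-f(H))\big].\tag{2.3}
\end{equation}}

\head{Proposition 2.2.} {\it Under (1.1), for all $p\ge1$,
\begin{equation}
\|F_J-\E F_J\|_{2p}\le C\left(\frac{\sqrt{p\,(1+\|n_J\|_p)}}{w}+\frac{p}{w^2}\right).\tag{2.4}
\end{equation}}

Estimate (2.4) has the right growth in $p$. However, it involves the larger interval, which may contain arbitrarily many more eigenvalues than $J$. Estimate (2.3) controls only the variance, but it sees only the eigenvalues in $J$. We use (2.3) to get a first bound on the number of eigenvalues that does not depend on $N$. Then we improve this bound by a recurrence based on (2.4).

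The main difficulty is the following. When $H_{xy}$ changes, the first-order variation of $F$ is $f'(H)_{xy}$, and the sum of its squares over $x,y$ is under control. The second-order variation is not square-summable in this way. For (2.4) we cancel it by an exact trapezoid rule. For (2.3) we average it over the row $x$, using the fact that a row with a large variance rarely carries an eigenvector.

\subsection{Variation of one element}

We call a Hermitian matrix $\tilde H$ a neighbour of $H$ at the position $i=(x,y)$, $x\le y$, if $\Delta=\tilde H-H$ vanishes outside the places $(x,y)$ and $(y,x)$, and $\delta=\Delta_{xy}$ satisfies $|\delta|\le1$. Then $\|\Delta\|\le1$, and $\Delta$ has at most one positive and one negative eigenvalue. A tilde marks the objects built from $\tilde H$. Both lemmas of this subsection are deterministic.

\head{Lemma 2.1.} {\it Let $G=(E+\ii w-H)^{-1}$ and $\phi_{xy}=h(H)_{xx}\|Ge_y\|$. If $w_0$ is large enough, then
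\begin{equation}
\big|F(\tilde H)-F(H)-\Tr f'(H)\Delta\big|\le\frac{C|\delta|^2}{w}\big(\phi_{xy}+\phi_{yx}+\tilde\phi_{xy}+\tilde\phi_{yx}\big)\le\frac{C}{w^2}.\tag{2.5}
\end{equation}}

\noindent{\it Proof.} We pass to the unitary matrix $U=e^{2\pi\ii f(H)}$, which does not distinguish the eigenvalues above $J$ from those below $J$. Put
$$\kappa(\lambda,\tilde\lambda)=e^{2\pi\ii(f(\tilde\lambda)-f(\lambda))}-1 .$$
For all real $\lambda,\tilde\lambda$,
\begin{equation}
\big|\kappa-2\pi\ii f'(\lambda)(\tilde\lambda-\lambda)\big|+|\kappa|^2\le C\big(h(\lambda)+h(\tilde\lambda)\big)\frac{(\tilde\lambda-\lambda)^2}{w\,(w+|\tilde\lambda-\lambda|)}.\tag{2.6}
\end{equation}
Indeed, if $|\tilde\lambda-\lambda|\le w/4$, then $h\le C(h(\lambda)+h(\tilde\lambda))$ between the two points, and (2.6) follows from Taylor's formula and (2.2). Otherwise we use the bounds $|\kappa|\le C(h(\lambda)+h(\tilde\lambda))$ and $|f'|\le Ch/w$, which also follow from (2.2).

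Let $u_a$ and $\tilde u_b$ be orthonormal eigenvectors of $H$ and $\tilde H$. Put $p_{ab}=|\langle u_a,\tilde u_b\rangle|^2$ and $\kappa_{ab}=\kappa(\lambda_a,\tilde\lambda_b)$. Then
$$\Tr(\tilde UU^*-1)=\sum p_{ab}\kappa_{ab},\qquad\|\tilde U-U\|_\HS^2=\sum p_{ab}|\kappa_{ab}|^2,$$
$$\Tr f'(H)\Delta=\sum p_{ab}f'(\lambda_a)(\tilde\lambda_b-\lambda_a),\qquad p_{ab}(\tilde\lambda_b-\lambda_a)^2=|\langle u_a,\Delta\tilde u_b\rangle|^2 .$$
In particular $\|\tilde U-U\|_\HS\le C\|\Delta\|_\HS/w\le1/2$ if $w_0$ is large. The same holds for $H+\theta\Delta$, $0\le\theta\le1$, in place of $\tilde H$. Since $\det U=e^{2\pi\ii F(H)}$, continuity in $\theta$ gives
$$2\pi\ii\big(F(\tilde H)-F(H)\big)=\Tr\Log(\tilde UU^*),$$
where $\Log$ is the principal branch. The right-hand side differs from $\Tr(\tilde UU^*-1)$ by at most $\|\tilde U-U\|_\HS^2$.

If $\lambda\in J$, then $|E+\ii w-\tilde\lambda|\le\sqrt2\,(w+|\tilde\lambda-\lambda|)$. So (2.6) bounds the left-hand side of (2.5) by
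$$\frac Cw\Big(\Tr h(H)\Delta|\tilde G|\Delta+\Tr h(\tilde H)\Delta|G|\Delta\Big),$$
where $|G|=(G^*G)^{1/2}$. The first trace is at most
$$2|\delta|^2\big(h(H)_{xx}|\tilde G|_{yy}+h(H)_{yy}|\tilde G|_{xx}\big).$$
Since $\tilde G=(1+\tilde G\Delta)G$, we have $|\tilde G|_{yy}\le\|\tilde Ge_y\|\le2\|Ge_y\|$. The second trace is treated in the same way. Finally, $\phi_{xy}\le1/w$. Lemma 2.1 is proved.

\head{Lemma 2.2.} {\it There are functions $a_i(H)\ge0$ such that $\sum_ia_i(H)^2\le Cn_J/w^2$ and, for every neighbour $\tilde H$ at the position $i$,
\begin{equation}
|F(\tilde H)-F(H)|\le a_i(H)+\min\{a_i(\tilde H),\,C/w^2\}.\tag{2.7}
\end{equation}}

\noindent{\it Proof.} Let $z=\lambda+\ii\eta$ with $\lambda\in J$ and $\eta>0$. The polynomial $P(\theta)=\det(z-H-\theta\Delta)$ has degree at most two. So the trapezoid rule $P(1)-P(0)=\frac12(P'(0)+P'(1))$ is exact. It reads
\begin{equation}
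P(1)\,(1+\tilde g)=P(0)\,(1-g),\qquad g=\tfrac12\Tr(z-H)^{-1}\Delta,\quad\tilde g=\tfrac12\Tr(z-\tilde H)^{-1}\Delta .\tag{2.8}
\end{equation}

Consider the spectral shift $\xi=\N_{\tilde H}-\N_H$ and the function $L(z)=\int\xi(t)(t-z)^{-1}dt$. Then
$$F(\tilde H)-F(H)=\int f'\xi,\qquad e^{L}=P(1)/P(0),\qquad \im L(\lambda+\ii0)=\pi\xi(\lambda)\ \hbox{ a.e.}$$
By interlacing $|\xi|\le1$, so $|\im L|\le\pi$. Also $e^L=\det(1-(z-H)^{-1}\Delta)$ and $e^{-L}=\det(1+(z-\tilde H)^{-1}\Delta)$. These are determinants of rank two perturbations of the identity, so $|\re L|\le2\log(1+1/\eta)$.

Split $g=g_\inn+g_\out$ according to whether the eigenvalue of $H$ belongs to $[E-w,E+2w]$ or not, and do the same for $\tilde g$. The functions $g_\out$ and $\tilde g_\out$ are analytic for $\re z\in J$, real on $J$, and bounded by $1/w\le1/4$. So the function
$$L_0=L-\Log(1-g_\out)+\Log(1+\tilde g_\out)$$
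has the same imaginary part on $J$ as $L$. We claim that
\begin{equation}
|L_0|\le C\big(1+\log(1+1/\eta)\big)\,\epsilon,\qquad\epsilon=|g_\inn|+|\tilde g_\inn|.\tag{2.9}
\end{equation}
For $\epsilon>1/4$ this follows from the bounds on $L$. For $\epsilon\le1/4$, relation (2.8) shows that $L_0$ is equal modulo $2\pi\ii$ to
$$\Log\Big(1-\frac{g_\inn}{1-g_\out}\Big)-\Log\Big(1+\frac{\tilde g_\inn}{1+\tilde g_\out}\Big).$$
The modulus of this number is at most $2\epsilon\le1/2$, and $|\im L_0|\le\pi+2/3$. So the two numbers coincide, and (2.9) follows.

Now we use an almost analytic extension of $f'$. Fix a smooth function $\chi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. The function
$$\Psi(z)=\big(f'(\lambda)+\ii\eta f''(\lambda)\big)\chi(\eta/w)$$
satisfies $|\bar\partial\Psi|\le C\eta/w^3$. By the Stokes formula,
$$|F(\tilde H)-F(H)|\le\Big|\int_Jf'(\lambda)L_0(\lambda+\ii0)\,d\lambda\Big|\le\frac{C}{w^3}\int_J\int_0^w\eta\,|L_0|\,d\eta\,d\lambda .$$
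Put $G^\inn(z)=(z-H)^{-1}{\bf 1}_{[E-w,E+2w]}(H)$. Then $|g_\inn|\le|G^\inn_{xy}|+|G^\inn_{yx}|$. Define
$$a_i(H)=2|f'(H)_{xy}|+\frac{C}{w^3}\int_J\int_0^w\eta\big(1+\log(1+1/\eta)\big)\big(|G^\inn_{xy}|+|G^\inn_{yx}|\big)\,d\eta\,d\lambda .$$
By (2.9), $|F(\tilde H)-F(H)|\le a_i(H)+a_i(\tilde H)$. By (2.5), the same difference is at most $a_i(H)+C/w^2$. Finally, $\|G^\inn\|_\HS\le\sqrt{n_J}/\eta$ and $\|f'(H)\|_\HS\le C\sqrt{n_J}/w$. The bound on $\sum a_i^2$ follows from Minkowski's inequality. Lemma 2.2 is proved.

\subsection{Proof of Proposition 2.1}

We need an estimate for one row.

\head{Lemma 2.3.} {\it Let $r=(r_1,\dots,r_m)$ have independent complex components, each with values in a set of diameter at most $1$. Let $R$ be a deterministic matrix with $\|R\|\le1$. Put
$$Q=1+\|Rr\|^2,\qquad\omega_y=\|Re_y\|^2\big(|r_y-\E r_y|^2+\Var r_y\big),$$
and let $\E_y$ be the conditional expectation given $r_1,\dots,r_y$. Then for every function $\psi(r)\ge0$,
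\begin{equation}
\sum_{y=1}^m\E\Big[\omega_y\big(\E_y\sqrt{\psi/Q}\,\big)^2\Big]\le C\,\E\psi .\tag{2.10}
\end{equation}}

\noindent{\it Proof.} Put $\Gamma_y=1+\sum_{j>y}\omega_j$ and $\Lambda_y=\E\Gamma_y$. The $\omega_j$ are independent and lie in $[0,2]$. Hence $\E e^{\Gamma_y/\Lambda_y}\le C$ and $\E_y\Gamma_y^4\le C\Lambda_y^4$.

Given $r_1,\dots,r_y$, the norm $\|Rr\|$ is a convex $1$-Lipschitz function of the other components. Let $\nu$ be its conditional median. By Talagrand's inequality (5.1),
$$\tfrac12(\Lambda_y-1)\le\E_y\|Rr\|^2\le2\nu^2+C$$
and
$$\E_yQ^{-4}\le(1+\nu^2/4)^{-4}+4e^{-\nu^2/16}\le C\Lambda_y^{-4}.$$
Therefore $\E_y(\Gamma_y^2/Q^2)\le C$. The Cauchy--Schwarz inequality gives
$$\big(\E_y\sqrt{\psi/Q}\,\big)^2\le\E_y\frac{\psi Q}{Q^2+\Gamma_y^2}\cdot\E_y\frac{Q^2+\Gamma_y^2}{Q^2}\le C\,\E_y\frac{\psi Q}{Q^2+\Gamma_y^2}.$$
Since $\omega_y=\Gamma_{y-1}-\Gamma_y$ and $\Gamma_{y-1}\le3\Gamma_y$, we have for every realization
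$$\sum_y\frac{\omega_yQ}{Q^2+\Gamma_y^2}\le9\int_0^\infty\frac{Q\,d\Gamma}{Q^2+\Gamma^2}=\frac{9\pi}2 .$$
As $\omega_y$ depends only on $r_y$, this proves (2.10).

\medskip
Now we estimate the terms $\phi_{xy}$ of Lemma 2.1. Fix $x$. Let $r$ be the $x$-th column of $H$ without its diagonal element. Let $R_x$ be the resolvent at $E+\ii w$ of the matrix $H$ with the $x$-th row and column removed, extended by $R_xe_x=0$. Put
$$Q_x=1+\|R_xr\|^2,\qquad\psi_x=(h^2(H))_{xx}.$$
The Schur complement formula reads
$$Ge_y=R_xe_y+G_{xy}\,(e_x+R_xr).$$
Taking $y=x$, we get
$$w\|Ge_x\|^2=|\im G_{xx}|\le|G_{xx}|=Q_x^{-1/2}\|Ge_x\|,$$
that is, $w\|Ge_x\|\le Q_x^{-1/2}$. Since ${\bf 1}_J(H)\le2w^2G^*G$,
$$h(H)_{xx}\le\|{\bf 1}_J(H)e_x\|\,\|h(H)e_x\|\le\sqrt{2\psi_x/Q_x}.$$
Hence
\begin{equation}
\phi_{xy}\le\sqrt{2\psi_x}\,|G_{xy}|+\sqrt2\,\Theta_{xy},\qquad\Theta_{xy}=\|R_xe_y\|\sqrt{\psi_x/Q_x}.\tag{2.11}
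\end{equation}
Note that $\Theta_{xx}=0$.

Order the positions $i$ in any way. Let $\tilde H$ be the matrix $H$ with the element $i$ replaced by an independent copy, and let $\E_{>i}$ denote integration over the elements that come after $i$. The martingale decomposition of $F$ and Jensen's inequality give
$$\Var F\le\sum_i\E\big(\E_{>i}|F(\tilde H)-F(H)|\big)^2 .$$
We insert (2.5) and (2.11). The variable $\delta$ is not affected by $\E_{>i}$, and $|\delta|\le1$. The terms with a tilde give the same contribution as those without it, by the symmetry between the element $i$ and its copy. Therefore
$$\Var F\le C\,\E\Tr f'(H)^2+\frac{C}{w^2}\,\E\sum_{x,y}\psi_x|G_{xy}|^2+\frac{C}{w^2}\sum_x\sum_{y\ne x}\E\Big[|\delta|^2\big(\E_{>i}\Theta_{xy}\big)^2\Big],$$
where $i$ in the last sum is the position of the pair $\{x,y\}$. The first two terms are at most $Cw^{-2}\,\E\Tr h^2(H)$, by (2.2) and because $\|G\|\le1$.

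In the last term, fix $x$. Integration over the copy turns $|\delta|^2$ into $|r_y-\E r_y|^2+\Var r_y$. By Jensen's inequality, the term can only increase if $\E_{>i}$ acts only on the components of $r$. We then condition on all the other elements of $H$. The matrix $R_x$ becomes deterministic, and Lemma 2.3 bounds the sum over $y$ by $C\,\E\psi_x$. Thus
$$\Var F\le Cw^{-2}\,\E\Tr h^2(H),$$
and (2.3) follows from (2.2).

\subsection{Proof of Proposition 2.2}

We use the entropy method in the form of \cite{AS}. Let $\beta=C/w^2$ be the constant of (2.7), and put $V=\sum_ia_i(H)^2$. By (2.5), $F$ changes by at most $\beta_1=C/w$ between neighbours. Put
$$Y=(F-\E F)_++2p\beta+\beta_1 .$$
This function satisfies (2.7) as well, and $Y\le2\tilde Y$ for any two neighbours. Let $2\le s\le2p$. If $Y>\tilde Y$, then
$$(Y^s-\tilde Y^s)\log(Y^s/\tilde Y^s)\le2s^2\,Y^{s-2}(Y-\tilde Y)^2 .$$

There are two cases. If $Y-\tilde Y>2\beta$, then (2.7) gives $Y-\tilde Y\le2a_i(H)$. If $0<Y-\tilde Y\le2\beta$, then $Y^{s-2}\le e^2\tilde Y^{s-2}$ and $Y-\tilde Y\le a_i(H)+a_i(\tilde H)$. In both cases
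$$Y^{s-2}(Y-\tilde Y)^2\le C\big(a_i(H)^2\,Y^{s-2}+a_i(\tilde H)^2\,\tilde Y^{s-2}\big).$$
So (5.2) and H\"older's inequality give
$$\Ent(Y^s)\le Cs^2\,\E(VY^{s-2})\le Cs^2\|V\|_p\|Y\|_s^{s-2}.$$
Consequently
$$\frac{d}{ds}\|Y\|_s^2=\frac{2}{s^2}\,\|Y\|_s^{2-s}\Ent(Y^s)\le C\|V\|_p .$$
By the Efron--Stein inequality and (2.7), $\Var F\le2\E V$. Integrating from $2$ to $2p$, we obtain
$$\|(F-\E F)_+\|_{2p}\le C\Big(\sqrt{p\|V\|_p}+p\beta+\beta_1\Big).$$
The same argument applies to $-F$. Since $V\le Cn_J/w^2$, this proves (2.4).

\subsection{Recurrent estimates and proof of Theorem 2.1}

Let $q\ge1$ and $E_-<E_+$ be such that
\begin{equation}
\Prob\{\lambda_k\le E_-\}\ge e^{-q},\qquad\Prob\{\lambda_k\ge E_+\}\ge e^{-q}.\tag{2.12}
\end{equation}
We prove that $E_+-E_-\le C\sqrt q$. Taking a median of $\lambda_k$ for one of the two points, we then get a sub-Gaussian bound about the median. This implies (2.1) with a smaller $c$.

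We may increase $q$ to a power of two, $q\ge2$. In the first three steps below we remove from $[E_-,E_+]$ pieces of total length at most $C\sqrt q$. If the interval is too short for one of these steps, there is nothing to prove.

Let $J\subset[E_-,E_+]$. Then $F_J\le k-1$ on the first event of (2.12), and $F_J\ge k$ on the second one. So both $k-\E F_J$ and $\E F_J-k+1$ are at most $e^{q/p}\|F_J-\E F_J\|_p$, for every $p\ge1$. Hence
\begin{equation}
\max\{\tfrac12,\ |\E F_J-k|\}\le e^{q/p}\,\|F_J-\E F_J\|_p .\tag{2.13}
\end{equation}
Denote by $n(r)$ the number of eigenvalues in $[E_-+r,\,E_+-r]$.

\medskip
\noindent{\it Step 1: a bound that does not depend on $N$.} Let $f_\pm$ and $F_\pm$ correspond to the intervals $[E_-,E_-+w_0]$ and $[E_+-w_0,E_+]$. Put $m=\E(F_--F_+)$. We have
$$f_--f_+\ge f_-(1-f_-)+f_+(1-f_+).$$
So Proposition 2.1 gives $\Var F_\pm\le Cm$. Then (2.13) with $p=2$ gives $m\le Ce^{q/2}\sqrt m$. Therefore
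$$\E\,n(w_0)\le m\le Ce^{q}.$$

\noindent{\it Step 2: higher moments.} From now on $F_\pm$ correspond to the intervals
$$[E_-+r+w,\ E_-+r+2w],\qquad[E_+-r-2w,\ E_+-r-w].$$
For both of them $n_J\le n(r)$, and
\begin{equation}
n(r+2w)\le F_--F_+\le n(r).\tag{2.14}
\end{equation}
Take $w=w_0$. By (2.14) and (2.4),
$$\|n(r+2w_0)\|_{2p}\le\E\,n(r)+\sum_\pm\|F_\pm-\E F_\pm\|_{2p}\le C\big(\|n(r)\|_p+p\big).$$
We apply this with $p=1,2,4,\dots,q/2$, starting from Step 1. We obtain
$$\|n(r_1)\|_q\le e^{Cq},\qquad r_1=w_0(1+2\log_2q).$$

\noindent{\it Step 3: the recurrence.} By (2.14), $\|n(r+2w)\|_q\le\sum_\pm\|F_\pm-k\|_q$. Using (2.13) and (2.4) with $p=q$, we get
\begin{equation}
\|n(r+2w)\|_q\le C\left(\frac{\sqrt{q\,(1+\|n(r)\|_q)}}{w}+\frac{q}{w^2}\right).\tag{2.15}
\end{equation}
Suppose that $\|n(r)\|_q\le X$ with $X\ge1$, and choose $w=w_0+\sqrt q\,X^{-1/4}$. Then (2.15) gives $\|n(r+2w)\|_q\le C_1X^{3/4}$ with an absolute constant $C_1\ge2$. As long as $X\ge C_1^8$, we have
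$$C_1X^{3/4}\le X^{7/8}\le X/2 .$$
So we start with $X=e^{Cq}$ and replace $X$ by $X^{7/8}$ until it drops below $C_1^8$. This takes at most $C\log q$ steps. The numbers $X^{-1/4}$ grow at least geometrically and stay below $1$, so their sum is bounded. Thus the sum of all the widths $w$ is at most $C\sqrt q$. We conclude that
$$\|n(r_2)\|_q\le C\qquad\hbox{for some }r_2\le C\sqrt q .$$

\noindent{\it Step 4: conclusion.} Let $J$ be the middle third of $[E_-+r_2,E_+-r_2]$, and let $w$ be its length. We may assume that $w\ge w_0$. Here $n_J=n(r_2)$, so (2.13) and (2.4) with $p=q$ give
$$\frac12\le C\Big(\frac{\sqrt q}{w}+\frac q{w^2}\Big).$$
Hence $w\le C\sqrt q$, and $E_+-E_-=3w+2r_2\le C\sqrt q$. Theorem 2.1 is proved.

\section{Location of the eigenvalues}

\subsection{Main result and the scheme of the proof}

Let $N\ge2$ and put
$$\ell=\log\Big(e+\frac{\sigma^2}{\log N}\Big).$$
Since $\sigma^2\le N$, we have $1\le\ell\le C\log N$.

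\head{Theorem 3.1.} {\it Under (1.1), we have $|\E\lambda_k-\gamma_k|\le C\sqrt{\ell\log N}$ for all $k$. Moreover, for all $t\ge0$,
\begin{equation}
\Prob\Big\{\max_k|\lambda_k-\gamma_k|\ge C\sqrt{\ell\log N}+t\Big\}\le2e^{-ct^2}.\tag{3.1}
\end{equation}}

\noindent{\it Remark.} The error is $o(\sigma)$ when $\sigma^2/\log N\to\infty$. We show in section 4 that neither this condition nor the factor $\sqrt{\log N}$ can be improved. We do not know whether the factor $\sqrt\ell$ can be removed.

\medskip
Because of Theorem 2.1, it is enough to estimate the mean counting function.

\head{Proposition 3.1.} {\it Suppose that (1.1) holds and that each element takes finitely many values. Then for all real $E$,
\begin{equation}
\E\,\N_H\big(E+C\sqrt{\ell\log N}\big)\le\N_\free(E)+\tfrac14 .\tag{3.2}
\end{equation}}

We prove this by a maximum principle on the space of all product laws. The laws of the elements follow the Wright--Fisher diffusion, which is a localization process in the spirit of \cite{El}. The randomness that is not yet revealed is replaced by its free model. The errors are absorbed by a matrix-valued spectral parameter $B$, on which we put an exponential penalty.

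Walks in which the undecided variables are replaced by free ones appear in \cite{WLZ} and in the work on matrix discrepancy \cite{Ka,EJ}. The latter papers regularize Lehner's formula for the extreme edge, and \cite{EJ} adds semicircular noise for this purpose. Here the role of Lehner's formula is played by the identity (3.8) below, which holds in the whole spectrum.

\subsection{Main technical result}

Let $\mu=(\mu_i)$ be any product law on the finite set of values of $H$. Denote by $A_\mu$ its mean and by $S=S_\mu$ the map (1.3). Let $X_i$ be the part of $H-A_\mu$ that is carried by the position $i$. Then $\|X_i\|\le1$.

For each $i$ choose a real orthonormal basis $\{g_\alpha,\ \alpha\in I_i\}$ of the centered functions in $L^2(\mu_i)$. Put
$$D_\alpha=\E_\mu\,g_\alpha X_i,\qquad T_\alpha(Y)=\E_\mu\,g_\alpha X_iYX_i .$$
Then $X_i=\sum_{\alpha\in I_i}g_\alpha D_\alpha$, so (1.3) holds with these $D_\alpha$. Since $\Var H_{xy}\le1/2$,
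\begin{equation}
\sum_\alpha|\Tr D_\alpha Y|^2\le\|Y\|_\HS^2,\qquad\Big\|\sum_\alpha c_\alpha D_\alpha\Big\|_\HS^2\le\sum_\alpha|c_\alpha|^2 .\tag{3.3}
\end{equation}
The second inequality is dual to the first. For small real $\theta$, replace $\mu_i$ by $(1+\theta g_\alpha)\mu_i$. Then $A_\mu$ becomes $A_\mu+\theta D_\alpha$, and $S$ becomes
$$S_{\alpha,\theta}(Y)=S(Y)+\theta T_\alpha(Y)-\theta^2D_\alpha YD_\alpha .$$
We write $\partial_\alpha^2$ for the second derivative along this line at $\theta=0$.

Fix $\eta>0$ and put $\chi(\lambda)=\frac12+\frac1\pi\arctan(\lambda/\eta)$. For a Hermitian matrix $K$ define
$$\cY=K\otimes1+\sum_\alpha D_\alpha\otimes s_\alpha+1\otimes s_0,\qquad\N_\eta(K,S)=(\Tr\otimes\tau)\chi(\cY),$$
where $s_0$ is one more free semicircular variable. The covariance map of $\cY$ is $\cS(Y)=S(Y)+Y$. Put
$$M=({\rm id}\otimes\tau)(-\ii\eta-\cY)^{-1},\qquad\rho=\frac1\pi\im M>0 .$$
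Then $\rho$ is the gradient of $\N_\eta$ with respect to $K$. The imaginary part of (1.4) gives
\begin{equation}
M\cS(\rho)M^*\le\rho,\qquad M^*\cS(\rho)M\le\rho .\tag{3.4}
\end{equation}

\head{Lemma 3.1.} {\it For all $\mu$ and $K$ there are Hermitian matrices $V_\alpha$, $W_\alpha$ such that
\begin{equation}
\sum_\alpha\Tr\rho\,(V_\alpha^2+W_\alpha^2)\le9\Tr\rho,\tag{3.5}
\end{equation}
\begin{equation}
\sum_\alpha\frac{d^2}{d\theta^2}\Big[\N_\eta\big(K+\theta(D_\alpha-V_\alpha),S_{\alpha,\theta}\big)+\N_\eta(K-\theta W_\alpha,S)\Big]_{\theta=0}\le2\Tr\rho .\tag{3.6}
\end{equation}}

\noindent{\it Proof.} By (3.4), $M\rho M^*\le\rho$ and $M^*\rho M\le\rho$. So $\rho^{1/2}M^*\rho^{-1/2}$ and $\rho^{1/2}M\rho^{-1/2}$ are contractions. Their product is similar to $M^*M$, hence $\|M\|\le1$. Also $\Tr\rho S(M^*M)=\Tr MS(\rho)M^*$, so (3.4) gives
\begin{equation}
\Tr\rho\,S(M^*M)\le\Tr\rho,\qquad\Tr\rho\,S(MM^*)\le\Tr\rho .\tag{3.7}
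\end{equation}
We define $V_\alpha$ and $W_\alpha$ by
$$V_\alpha+\ii W_\alpha=U_\alpha=S(MD_\alpha M)+MD_\alpha M+T_\alpha(M).$$
Let us show that each of the three terms $Y_\alpha$ of $U_\alpha$ satisfies $\sum_\alpha\Tr\rho\,Y_\alpha^*Y_\alpha\le\Tr\rho$.

For the first term, take a vector $v$ and put $v_\beta=MD_\beta v$ and $Z_x=\sum_\beta v_\beta e_x^*D_\beta$. The $x$-th coordinate of $S(MD_\alpha M)v$ is $\Tr D_\alpha Z_xM$. We use both inequalities (3.3), much as in \cite{BKNPW}:
$$\sum_\alpha\|S(MD_\alpha M)v\|^2\le\sum_x\|Z_x\|_\HS^2=\sum_y\Big\|\sum_\beta v_\beta(y)D_\beta\Big\|_\HS^2\le\langle v,S(M^*M)v\rangle .$$
For the second term, the sum in question is equal to
$$\Tr M\rho M^*S(M^*M)\le\Tr\rho S(M^*M).$$
For the third term, Bessel's inequality gives
$$\sum_\alpha\|T_\alpha(M)v\|^2\le\sum_i\E_\mu\|X_iMX_iv\|^2\le\langle v,S(M^*M)v\rangle .$$
In all three cases the claim follows from (3.7). So $\sum\Tr\rho\,U_\alpha^*U_\alpha\le9\Tr\rho$. The same bound holds for $U_\alpha U_\alpha^*$, since passing to $U_\alpha^*$ replaces $M$ by $M^*$. This proves (3.5).

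We turn to (3.6) and omit the index $\alpha$. Let $\cL$ be the inverse of the map $Y\mapsto M^{-1}YM^{-1}-\cS(Y)$. It is symmetric with respect to the bilinear form $\Tr YY'$. Put $P=D-V+T(M)$. By (5.5), the term of (3.6) with index $\alpha$ is equal to
$$\frac1\pi\im\Tr\big[P\cL(P)+W\cL(W)-MDMD\big].$$
The first two summands can be written as $\Tr(P+\ii W)\cL(P-\ii W)$. By the choice of $U$,
$$P-\ii W=D-\cS(MDM),\qquad P+\ii W=D-\cS(M^*DM^*)+2\pi\ii\,T(\rho).$$
The first relation means that $\cL(P-\ii W)=MDM$. The number $\Tr\cS(Y^*)Y$ is real for every $Y$. Therefore
\begin{equation}
\frac1\pi\im\Tr\big[P\cL(P)+W\cL(W)-MDMD\big]=2\re\Tr T(\rho)MDM .\tag{3.8}
\end{equation}
The sum of (3.8) over $\alpha$ is $2\re\sum_i\E_\mu\Tr\rho X_iMX_iMX_i$. By the Cauchy--Schwarz inequality and $\|X_i\|\le1$, it is at most
$$2\big(\Tr\rho S(MM^*)\big)^{1/2}\big(\Tr\rho S(M^*M)\big)^{1/2}\le2\Tr\rho .$$
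Lemma 3.1 is proved.

\subsection{Proof of Proposition 3.1}

Let $H$ and $H'$ be independent with law $\mu$. Let $Z_s$ be obtained from $H-H'$ by keeping each position independently with probability $e^{-s}$ and putting zero in the other positions. For $L>0$ define
$$u(s,\mu)=\E_\mu\,\N_H(0)-N\,\E\big(\|Z_s\|-L\big)_+^2 .$$
This function solves the equation
\begin{equation}
\partial_su=\frac12\sum_\alpha\partial_\alpha^2u .\tag{3.9}
\end{equation}
Indeed, its first term is affine in each $\mu_i$ and does not depend on $s$. As a function of $\mu_i$ and of the probability $p_i$ of keeping the position $i$, the second term has the form
$$p_i\iint\Xi(\zeta-\zeta')\,d\mu_i(\zeta)\,d\mu_i(\zeta')+(1-p_i)\,\Xi(0).$$
On the support of $\mu_i$ we have
$$\sum_{\alpha\in I_i}g_\alpha(\zeta)g_\alpha(\zeta')=\delta_{\zeta\zeta'}/\mu_i(\zeta)-1 .$$
So $\frac12\sum_{\alpha\in I_i}\partial_\alpha^2$ acts on this term as $-p_i\,\partial/\partial p_i$, and (3.9) follows.

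For $t>0$ put $r(s)=3L+6+(2+5t)s$. For $0\le s\le\ell$ and Hermitian $B$ define
$$\Phi(s,\mu,B)=\N_\eta(A_\mu-B,S_\mu)+\Tr e^{t(B+r(s))}-u(s,\mu).$$
We claim that
\begin{equation}
\Phi\ge-N\eta .\tag{3.10}
\end{equation}
The function $\Phi$ attains its minimum, see subsection 5.3. Suppose that this happens at a point with $s>0$. The derivative in $B$ vanishes there, so
$$te^{t(B+r(s))}=\rho .$$

Take the matrices of Lemma 3.1 with $K=A_\mu-B$. For each $\alpha$ consider two lines through the point of minimum. Along the first one, $\mu_i$ becomes $(1+\theta g_\alpha)\mu_i$ and $B$ becomes $B+\theta V_\alpha$. Along the second one, $\mu$ is fixed and $B$ becomes $B+\theta W_\alpha$. The second derivatives of $\Phi$ along all these lines are non-negative.

For Hermitian $B_0$ and $V$, the second derivative of $\Tr e^{B_0+\theta V}$ at $\theta=0$ is at most $\Tr e^{B_0}V^2$, because the logarithmic mean does not exceed the arithmetic mean. Summing over the lines and using (3.5), (3.6) and (3.9), we get
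$$0\le(2+9t)\Tr\rho-2\,\partial_su .$$
Hence
$$\partial_s\Phi=(2+5t)\Tr\rho-\partial_su>0 .$$
This is impossible at a point of minimum with $s>0$. So it is enough to check (3.10) for $s=0$.

Put $\varpi=\E_\mu(\|H-A_\mu\|-L)_+^2$. By Jensen's inequality, $u(0,\mu)\le\E_\mu\N_H(0)-N\varpi$. If $\varpi\ge1$, then $u(0,\mu)\le0$ and $\Phi\ge0$. Let $\varpi<1$. Then $\|S_\mu(1)\|\le(L+1)^2$, and therefore
$$\cY\ge(A_\mu-B-2L-4)\otimes1 .$$
Also $\Prob\{\|H-A_\mu\|>L+1\}\le\varpi$. Using Weyl's inequality, we obtain
$$u(0,\mu)\le\N_{A_\mu}(-L-1)\le\N_{A_\mu-B}(2L+5)+\N_B(-3L-6).$$
Since $\chi$ is increasing and $\chi(1)\ge1-\eta$, the first term on the right is at most $\N_\eta(A_\mu-B,S_\mu)+N\eta$. The second one is at most $\Tr e^{t(B+r(0))}$. This proves (3.10).

Now let $\mu$ be the law of $H$ and let $s=\ell$. The variances in each row of $Z_\ell$ add up to at most $2e^{-\ell}\sigma^2\le2\log N$. By (5.3), we can choose $L=C\sqrt{\log N}$ so that
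$$N\,\E(\|Z_\ell\|-L)_+^2\le1/10 .$$
Take $t=\sqrt{\log N/\ell}$ and $B=-r_*\cdot1$, where
$$r_*=r(\ell)+t^{-1}\log(10N)\le C\sqrt{\ell\log N}.$$
Then $\cY\le H_\free+r_*+2$. Letting $\eta\to0$ in (3.10), we obtain
$$\E\,\N_H(0)\le\N_\free(-r_*-3)+\tfrac15 .$$
Applying this to $H-E-r_*-3$, we get (3.2).

\subsection{Proof of Theorem 3.1}

Suppose first that each element takes finitely many values. Take $E=\gamma_k$ in (3.2). Its right-hand side is at most $k-1/4$, so Markov's inequality gives
$$\Prob\big\{\lambda_k\le\gamma_k+C\sqrt{\ell\log N}\big\}\ge\frac1{4k}\ge\frac1{4N}.$$
By Theorem 2.1,
$$\E\lambda_k\le\gamma_k+C\sqrt{\ell\log N}+C\sqrt{\log N}.$$
The spectral mass of $H_\free$ in $(-\infty,\gamma_k)$ is at most $N-k+1/2$. So the same argument for $-H$, with the index $N+1-k$ and $E=-\gamma_k$, gives the lower bound for $\E\lambda_k$.

In the general case, replace each element by its conditional expectation with respect to a fine finite partition of its range. This preserves (1.1) and the mean, and does not increase $\sigma$. As the partitions are refined, the matrices converge uniformly. The free models converge in norm if we build them from the square roots of the covariance matrices of $(\re H_{xy},\im H_{xy})$. So $\E\lambda_k$ and $\gamma_k$ converge, and the estimate passes to the limit.

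Finally, (3.1) follows from Theorem 2.1 and the union bound over $k$. The factor $N$ is absorbed by increasing $C$.

\section{Band matrices and random graphs}

\subsection{Band matrices}

Let $H^{(N,b)}=b^{-1/2}(h_{xy})$, where the $h_{xy}$, $x\le y$, are independent and centered, $|h_{xy}|\le K$, and
\begin{equation}
\sum_y\E|h_{xy}|^2=b\qquad\hbox{for all }x.\tag{4.1}
\end{equation}
This includes periodic band matrices of width $b$ in any dimension. Let $\gamma_k^{\rm sc}$ be the point to the right of which the semicircle law on $[-2,2]$ has mass $(k-1/2)/N$.

\head{Theorem 4.1.} {\it Every eigenvalue of $H^{(N,b)}$ satisfies
$$\Prob\{|\lambda_k-\E\lambda_k|\ge t\}\le2\exp(-c\,b\,t^2/K^2).$$
If $K$ is fixed and $b/\log N\to\infty$, then $\max_k|\lambda_k-\gamma_k^{\rm sc}|\to0$ with probability $1$.}

\medskip
\noindent{\it Proof.} The matrix $(h_{xy})/2K$ satisfies (1.1), so the first statement is Theorem 2.1. By (4.1), $S(1)=1$ for $H^{(N,b)}$. Hence (1.4) has a scalar solution, and the free model has the semicircle distribution. By (3.1) with $t=C\sqrt{\log N}$ and the Borel--Cantelli lemma, we have with probability $1$, for all large $N$,
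$$\max_k|\lambda_k-\gamma_k^{\rm sc}|\le CK\left[\frac{\log N}{b}\,\log\Big(e+\frac{b}{K^2\log N}\Big)\right]^{1/2}.$$
The right-hand side tends to zero. Theorem 4.1 is proved.

\medskip
For a non-periodic band, the sums (4.1) are at most $b$. Then $|\gamma_k|\le2$, and the same proof gives $\limsup\|H^{(N,b)}\|\le2$.

\subsection{Random graphs and optimality}

Let $H$ be the adjacency matrix of a random graph whose edges are present independently with arbitrary probabilities. Then (1.1) holds, so all its eigenvalues satisfy (2.1). Let $d$ be the largest expected degree. Then $\sigma^2\le d$, and Theorem 3.1 shows that for $d\gg\log N$
$$\max_k|\lambda_k-\gamma_k|=o(\sqrt d)$$
with probability tending to one. No condition on the edge probabilities is needed. In particular, if the spectrum of $H_\free$ has a gap of the order $\sqrt d$, then $H$ has a gap at the same place up to $o(\sqrt d)$. The number of eigenvalues above it is the number of points $\gamma_k$ above it.

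Let us show that the factor $\sqrt{\log N}$ in Theorem 3.1 is necessary. Let $\log N\le m\le\sqrt N$. Take $\lfloor N/(m+1)\rfloor$ disjoint stars with $m$ edges each. Put on the edges independent weights $0,1,-1$ with probabilities $1/2,1/4,1/4$. Up to a factor $2$, this matrix satisfies (1.1), and $\sigma^2=m/2$. We have
$$\gamma_1\le\|H_\free\|=2^{-1/2}\Big\|\sum_{j=1}^ms_j^2\Big\|^{1/2}=\frac{\sqrt m+1}{\sqrt2}.$$
On the other hand, $\lambda_1^2$ is the largest of $\lfloor N/(m+1)\rfloor$ independent binomial variables with parameters $m$ and $1/2$. With probability tending to one it exceeds $m/2+c\sqrt{m\log N}$. So
$$\lambda_1-\gamma_1\ge c\sqrt{\log N}.$$
When $m$ is a fixed multiple of $\log N$, this difference is of the order $\sigma$.

\section{Auxiliary relations}

\subsection{Known inequalities}

Consider independent complex variables, each with values in a set of diameter at most $1$. If $Z$ is a convex $1$-Lipschitz function of them with median $\nu$, then \cite{T,Me}
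\begin{equation}
\Prob\{|Z-\nu|\ge t\}\le4e^{-t^2/4}.\tag{5.1}
\end{equation}

Let $Y>0$ be a bounded function of independent variables. Let $\tilde Y_i$ be its value when the $i$-th variable is replaced by an independent copy. The Efron--Stein inequality says that $\Var Y\le\frac12\sum_i\E(Y-\tilde Y_i)^2$. The tensorization of the entropy and Jensen's inequality give \cite{BLM}
\begin{equation}
\Ent(Y):=\E\,Y\log Y-\E Y\log\E Y\le\sum_i\E\big[(Y-\tilde Y_i)_+\log(Y/\tilde Y_i)\big].\tag{5.2}
\end{equation}

Let $Z$ be an $N\times N$ Hermitian matrix with independent symmetrically distributed elements of modulus at most $1$. Suppose that the variances in each row add up to at most $v^2$. Then
\begin{equation}
\Prob\{\|Z\|\ge Cv+t\}\le CNe^{-ct^2}.\tag{5.3}
\end{equation}
For real matrices this is \cite[Corollary 3.12]{BvH}. In the complex case we apply it to the real part and to the symmetric dilation of the upper triangle of the imaginary part.

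\subsection{Derivatives of the counting function}

The map $S_\mu$ can be written in the form (1.3) with the coefficients $\sqrt{\mu_i(\zeta)}\,X_i(\zeta)$, where $\zeta$ runs over the values of the element $i$. So $M$ and $\N_\eta$ are continuous in $(K,\mu)$ and smooth along the lines used in section 3.

We denote the derivative along such a line by a dot. Equation (1.4) for $\cY$ gives
$$M^{-1}\dot MM^{-1}-\cS(\dot M)=P,\qquad P=\dot K+\dot S(M).$$
Taking $\dot S=0$, we see that the range of the complex linear map on the left contains all Hermitian matrices. So this map has an inverse $\cL$, and $\dot M=\cL(P)$.

Since $\im M>0$, the eigenvalues of $M$ lie in the upper half-plane. Put
$$\Omega=\Tr\big[\Log M-\tfrac12M\cS(M)\big].$$
The equation for $\dot M$ gives
\begin{equation}
\dot\Omega=\Tr\big[M\dot K+\tfrac12M\dot S(M)\big].\tag{5.4}
\end{equation}
Thus $\pi^{-1}\im\Omega$ and $\N_\eta$ have the same gradient $\rho$ with respect to $K$. Both tend to zero for $K=-r\cdot1$ as $r\to\infty$, so they coincide. We differentiate (5.4) once more. When $K$ is affine in the parameter, we obtain
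\begin{equation}
\pi\,\ddot\N_\eta=\im\Tr\big[P\cL(P)+\tfrac12M\ddot S(M)\big].\tag{5.5}
\end{equation}

\subsection{Existence of the minimum}

The pair $(s,\mu)$ runs over a compact set, and $\N_\eta$ and $u$ are bounded. So $B\le\Lambda_0$ on a sublevel set of $\Phi$, for some number $\Lambda_0>0$. For $\Lambda\ge\Lambda_0$, let $B_\Lambda$ be obtained from such a $B$ by raising to $-\Lambda$ all its eigenvalues that are below $-\Lambda$. Then $\|B_\Lambda\|\le\Lambda$. At this point
$$\rho\ge\frac{\eta}{\pi(\|\cY\|^2+\eta^2)}\ge c_1\Lambda^{-2},$$
where $c_1>0$ does not depend on $s$, $\mu$, $B$ or $\Lambda$. Let $\Pi$ be the spectral projection of $B$ on $(-\infty,-\Lambda)$. Except at finitely many values of $\Lambda$,
$$\frac{d}{d\Lambda}\Phi(s,\mu,B_\Lambda)=\Tr\Pi\big(\rho-te^{t(r(s)-\Lambda)}\big).$$
This is non-negative for all $\Lambda$ larger than some fixed $\Lambda_1$. Hence $\Phi(s,\mu,B_{\Lambda_1})\le\Phi(s,\mu,B)$. So the infimum of $\Phi$ is equal to its minimum over the compact set where $-\Lambda_1\le B\le\Lambda_0$.

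\end{document}
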